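\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[letterpaper,hmargin=1in,vmargin=1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newtheorem*{remark}{Remark}

\DeclareMathOperator{\Tr}{Tr}
\newcommand{\eps}{\varepsilon}
\newcommand{\BH}{\mathsf B}
\newcommand{\calA}{\mathcal A}
\newcommand{\calC}{\mathcal C}
\newcommand{\calE}{\mathcal E}

\begin{document}

\title[The heat trace determines domains with generic corners]{The heat trace determines conformally analytic domains with generic corners}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider plane domains whose Riemann map is given by the Schwarz--Christoffel formula with an arbitrary nonvanishing analytic factor in the integrand. This class contains all polygons and all analytic Jordan domains. We show that a corner of angle $\alpha$ contributes the powers $t^{m\pi/2\alpha}$, $m\ge1$, to the Dirichlet and Neumann heat traces. For all but countably many $\alpha$, their coefficients determine the domain near the corner. This answers Kac's question positively in an infinite-dimensional setting: two non-polygonal domains in the class, with generic corner angles and the same heat invariants, are congruent. We assume no symmetry, no convexity, and nothing about the billiard flow. For the Dirichlet problem, the second domain may also be any convex domain in the class, whatever its angles.
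\end{abstract}

\maketitle

\section{Introduction}

Kac asked whether a plane domain can be recovered from the eigenvalues of its Laplacian, and he approached the question through the short-time expansion of the heat trace \cite{Kac}. The answer is negative in general \cite{GWW}. Heat invariants do determine disks, and they distinguish triangles from one another \cite{GM}. For a smooth domain, however, each of them is an integral over the whole domain or its whole boundary \cite{MS,BG}. It is not known how to reconstruct a general analytic boundary from such integrals, and they have served mainly to prove compactness of isospectral sets \cite{OPS}.

Uniqueness theorems for infinite-dimensional families have come from the wave trace instead. Zelditch \cite{Z} proved uniqueness among analytic domains with a reflection symmetry that reverses a bouncing ball orbit. His theorem also covers certain symmetric domains with corners, although the corners play no role in the reconstruction. Hezari and Zelditch \cite{HZ} treated centrally symmetric analytic domains. Besides symmetry, these results require nondegeneracy of a periodic orbit and a simplicity condition on the length spectrum.

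A corner offers another way to localize. Its contribution to the constant term of the heat trace depends only on its angle \cite{BS,NRS}. Looi and Sher \cite{LS} showed that the coefficient of $t^{1/2}$ depends linearly on the curvatures of the two sides at the vertex. They determined the sign of this term and used it to extend a theorem of Enciso and G\'omez-Serrano \cite{EGS} on hearing polygons. See \cite{Sch} for related computations at curved cone points. One would like to continue to higher order and read off the entire Taylor series of the boundary. When the sides are smooth up to the vertex there are two obstacles. The corner terms are added to unknown boundary integrals of the same order, and the linear terms see only the part of the corner that is symmetric about the bisector.

This paper overcomes both obstacles for domains that are analytic in the sense of conformal mapping. The outcome, Theorem \ref{thm:main}, is that the heat invariants determine the whole domain.

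\begin{definition}
A bounded Jordan domain $\Omega$ is \emph{conformally analytic} if it is the image of the unit disk under a conformal map $f$ with
\begin{equation}\label{eq:SC}
f'(z)=e^{g(z)}\prod_{j=1}^n(1-z/z_j)^{\beta_j-1}.
\end{equation}
Here $g$ is holomorphic near the closed disk, $n\geq0$, the $z_j$ are distinct points of the unit circle, and $\beta_j\in(0,2)\setminus\{1\}$. We denote the class of these domains by $\calA$.
\end{definition}

The case $n=0$ gives all analytic Jordan domains, and every simple polygon arises with $g$ constant. In general $\Omega$ has a corner of angle $\alpha_j=\pi\beta_j$ at $P_j=f(z_j)$. Put $\nu_j=\pi/\alpha_j$. By Lemma \ref{lem:profile} below, in polar coordinates $(r,\varphi)$ at a corner the domain is locally
\begin{equation}\label{eq:profile}
\Theta(r^\nu)<\varphi<\alpha+\Theta(-r^\nu),\qquad \Theta(u)=\sum_{k\ge1}\theta_ku^k,
\end{equation}
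where the series is real and convergent. We call $\Theta$ the \emph{profile} of the corner. Reflection in the bisector replaces it by $\Theta^*(u)=-\Theta(-u)$, that is, it changes the sign of $\theta_k$ for every even $k$.

Throughout, we fix either the Dirichlet or the Neumann condition, take $\Delta\ge0$, and write $H_\Omega(t)=\Tr e^{-t\Delta}$. We give the variable $\theta_k$ the weight $k$. Our first theorem separates the corners from the sides.

\begin{theorem}\label{thm:expansion}
Let $\Omega\in\calA$ have angles $\alpha_j$ and profiles $\Theta_j$. As $t\to0$,
\begin{equation}\label{eq:expansion}
H_\Omega(t)\sim\sum_{l\ge-2}a_{l/2}\,t^{l/2}+\sum_{l\ge2}b_{l/2}\,t^{l/2}\log t
+\sum_{j=1}^n\ \sum_{\substack{m\ge1\\ m\nu_j\notin\mathbb Z}}\calC_m(\alpha_j,\Theta_j)\,t^{m\nu_j/2}.
\end{equation}
Here $\calC_m(\alpha,\Theta)$ is a homogeneous polynomial of weight $m$ in $\theta_1,\dots,\theta_m$. Its coefficients depend only on $\alpha$, and $\calC_m(\alpha,\Theta^*)=\calC_m(\alpha,\Theta)$. Moreover,
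\begin{equation}\label{eq:low}
a_0=\frac16+\frac1{24}\sum_{j=1}^n\Big(\beta_j+\frac1{\beta_j}-2\Big),\qquad
a_{1/2}=c_*\int_{\partial\Omega}\kappa^2\,ds,
\end{equation}
where $\kappa$ is the curvature of the sides, $c_*=1/(256\sqrt\pi)$ in the Dirichlet case, and $c_*=5/(256\sqrt\pi)$ in the Neumann case.
\end{theorem}

The second theorem inverts the map from a profile to its invariants. For odd $m$, let $L_m(\alpha)$ be the coefficient of $\theta_m$ in $\calC_m$. For even $i,k$, let $Q_{ik}(\alpha)$ be the coefficient of the monomial $\theta_i\theta_k$ in $\calC_{i+k}$. If $h$ is the heat kernel of a domain $X$ and $q$ is a smooth boundary point, set
\begin{equation}\label{eq:B}
\BH_X(t,q)=\begin{cases}\partial_n\partial_{n'}h(t;q,q')\big|_{q'=q}&\text{(Dirichlet)},\\[2pt]
-(\partial_t+\partial_s\partial_{s'})h(t;q,q')\big|_{q'=q}&\text{(Neumann)},\end{cases}
\end{equation}
where $\partial_n$ and $\partial_s$ are the normal and tangential derivatives. Write $\BH_\alpha(s)$ for this quantity on the infinite sector of angle $\alpha$, at time $1$ and at distance $s$ from the vertex. For both boundary conditions, $\BH_\pi=1/(4\pi)$.

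\begin{theorem}\label{thm:inverse}
For odd $m$,
\begin{equation}\label{eq:L}
L_m(\alpha)=2\int_0^\infty s^{1+m\pi/\alpha}\Big(\frac1{4\pi}-\BH_\alpha(s)\Big)\,ds,
\end{equation}
and in the Dirichlet case this has the sign of $\pi-\alpha$. Let $\calE$ be the set of $\alpha\in(0,2\pi)$ such that $\alpha/\pi$ is rational or some $L_m(\alpha)$ or $Q_{ik}(\alpha)$ vanishes. Then $\calE$ is countable. If $\alpha\notin\calE$ and
\[
\calC_m(\alpha,\Theta)=\calC_m(\alpha,\widetilde\Theta)\quad\text{for all }m\ge1,
\]
then $\widetilde\Theta=\Theta$ or $\widetilde\Theta=\Theta^*$.
\end{theorem}

\begin{remark} We note three points.
\begin{itemize}
\item The exceptional set does not depend on the profile, and no Taylor coefficient is assumed to be nonzero.
\item The Dirichlet integral \eqref{eq:L}, with $s^2$ in place of $s^{1+m\pi/\alpha}$, is the one found in \cite{LS}. Our derivation of \eqref{eq:L} and of its sign follows theirs.
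\item By \eqref{eq:low}, a domain in $\calA$ that is isospectral to a polygon is a polygon. In this class no convexity or admissibility hypothesis is needed.
\end{itemize}
\end{remark}

\subsection{Inverse spectral applications}

The genericity that we need concerns only the angles.

\begin{definition}
A domain in $\calA$ has \emph{generic angles} if $n\ge1$, no $\alpha_j$ lies in $\calE$, and the numbers $1,\beta_1,\beta_1^{-1},\dots,\beta_n,\beta_n^{-1}$ are linearly independent over $\mathbb Q$.
\end{definition}

Almost every vector of angles is generic. For a domain with one corner, only countably many angles are excluded. The following is the main result of the paper.

\begin{theorem}\label{thm:main}
Let $\Omega\in\calA$ have generic angles, and suppose that $\Omega$ is not a polygon. Let $\widetilde\Omega\in\calA$ have the same heat invariants as $\Omega$, as is the case if the two are isospectral. Then $\widetilde\Omega$ is congruent to $\Omega$ under any one of the following hypotheses.
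\begin{enumerate}
\item[(a)] $\widetilde\Omega$ has generic angles.
\item[(b)] $\widetilde\Omega$ is convex, and the boundary condition is Dirichlet.
\item[(c)] Every corner of $\Omega$ has $\alpha>\pi/\sqrt2$ and $\theta_1\neq0$.
\end{enumerate}
\end{theorem}

The two domains are not assumed to have the same angles or the same number of corners, and in (c) the domain $\widetilde\Omega\in\calA$ is arbitrary. In contrast with \cite{Z,HZ}, there is no symmetry assumption and no condition on periodic orbits.

The proof does not use the coefficients of $t,t^2,t^3,\dots$. Consequently it is enough that the eigenvalues satisfy $\lambda_k(\Omega)-\lambda_k(\widetilde\Omega)=O(k^{-N})$ for every $N$, since the difference of the heat traces is then smooth on $[0,\infty)$ and vanishes at $0$.

The theorem does not settle Kac's problem for smooth domains or for convex domains in general. Uniqueness is proved within $\calA$, and a corner is essential. Polygons are excluded because their expansion has only three terms. The theorem also does not apply to curved sides that are $C^\infty$ up to the vertices, as in \cite{LS}: our sides are analytic between the corners, but have the fractional expansion \eqref{eq:profile} at their ends.

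\subsection{Two families of examples}

\textbf{Domains with one corner.} Let $D$ be any analytic Jordan domain in the upper half-plane with $0\in\partial D$, and let $\beta\in(0,2)\setminus\{1\}$. Then $D^\beta=\{w^\beta:w\in D\}$ lies in $\calA$ and has one corner, of angle $\pi\beta$. By Theorem \ref{thm:main}(a), once countably many values of $\beta$ are removed, isospectral domains of this form are congruent.

\textbf{Convex domains.} Choose distinct points $z_j$ on the circle, numbers $\beta_j\in(0,1)$ with $\sum(1-\beta_j)<2$, and a real-analytic function $\rho\ge0$ on the circle with integral $2\pi-\pi\sum(1-\beta_j)$. Put
\[
g(z)=\text{const}-\frac1\pi\int_0^{2\pi}\log(1-ze^{-is})\,\rho(s)\,ds .
\]
Then $\operatorname{Re}(1+zf''/f')>0$, so \eqref{eq:SC} defines a convex domain, which is not a polygon. If its angles are generic, then for every $\rho$ its Dirichlet spectrum determines it among all convex domains in $\calA$.

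\subsection{Plan of the paper}

In Section \ref{sec:model} we place a corner in a family of model surfaces and show that the heat trace is holomorphic in the parameters. We also show that it is invariant under dilation up to a term with a classical expansion. In Section \ref{sec:corner} we integrate this relation and prove Theorem \ref{thm:expansion}. That step is a form of the singular asymptotics method of Br\"uning and Seeley \cite{BrS}.

Section \ref{sec:coefficients} contains the proof of Theorem \ref{thm:inverse}. The main difficulty is to show that $Q_{ik}$ is not identically zero. We avoid computing it. Instead we continue it meromorphically in the angle, beyond $2\pi$, to $\alpha=(i+k)\pi$. There the boundary integral $\int\kappa^2\,ds$ acquires a logarithmic divergence, which forces $Q_{ik}$ to have a pole. The profile is then recovered by alternating linear and quadratic equations, a pattern familiar from \cite{Z,CG}. In Section \ref{sec:global} we identify the angles and pass from a corner to the whole boundary.

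\section{The model corner}\label{sec:model}

\subsection{The profile}

\begin{lemma}\label{lem:profile}
Near each corner, a domain $\Omega\in\calA$ has the form \eqref{eq:profile} with $\nu=\pi/\alpha$. If the profile of one corner vanishes identically, then $\Omega$ is a polygon.
\end{lemma}

\begin{proof}
Integrating \eqref{eq:SC} shows that $(f-P_j)^{\nu}$ extends conformally to a neighborhood of $z_j$. After a rotation, $(\Omega-P_j)^\nu$ is therefore locally the region above an analytic graph $y=k(x)$, with $k(x)=O(x^2)$. The function $u=x\sqrt{1+(k(x)/x)^2}$ is an analytic coordinate on the graph. The points of the graph are $ue^{i\eta(u)}$, where $\eta=\arctan(k(x)/x)$ is analytic and vanishes at $0$. The region is thus $\eta(|w|)<\arg w<\pi+\eta(-|w|)$, which gives \eqref{eq:profile} with $\Theta=\eta/\nu$.

By \eqref{eq:SC}, on each side the tangent direction at $f(e^{is})$ is $\operatorname{Im}g(e^{is})$ plus an affine function of $s$, whose slope is the same for all sides. Its derivative therefore extends analytically to the whole circle. If it vanishes on an interval, all sides are straight.
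\end{proof}

\subsection{Locality}

We recall two standard facts about compact flat surfaces. First, if the boundary is smooth, the heat trace has an expansion $\sum_{l\ge-2}t^{l/2}\int\omega_l$, and there is a similar local expansion with a cutoff function inserted \cite{MS,BG}. Here $\omega_{-2}$ is $1/(4\pi)$ times the area element. For $l\geq-1$, $\omega_l$ is a boundary density given by a universal polynomial in $\kappa$ and its derivatives. Dilation by $\lambda$ multiplies $\int\omega_l$ by $\lambda^{-l}$, and
\[
\omega_0=\frac{\kappa\,ds}{12\pi},\qquad\omega_1=c_*\kappa^2\,ds .
\]
Second, even when there are corners, $\Tr(\psi e^{-t\Delta})$ depends up to $O(t^\infty)$ only on a neighborhood of the support of $\psi$. This follows from finite propagation speed and the Weyl bound on eigenvalues.

Suppose now that $X$ and $X'$ have smooth boundary apart from finitely many corners, and that their sets of corners have isometric neighborhoods $U$ and $U'$. A partition of unity gives
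\begin{equation}\label{eq:locality}
H_X(t)-H_{X'}(t)\sim\sum_{l\ge-2}t^{l/2}\Big(\int_{X\setminus U}\omega_l-\int_{X'\setminus U'}\omega_l\Big).
\end{equation}
This is uniform over compact families that are uniformly bi-Lipschitz and vary smoothly away from the corners, provided that $U$ and $U'$ have a fixed size.

\subsection{Holomorphic dependence}

We now let $\alpha>0$ and $\nu>0$ be \emph{independent} parameters. In particular, $\alpha$ may exceed $2\pi$. Fix a domain $M\subset(0,3)\times(0,1)$ in the $(r,y)$-plane which contains $(0,2)\times(0,1)$, is symmetric under $y\mapsto1-y$, and has smooth boundary in $r>0$. Fix also a smooth cutoff $\chi(r)$ equal to $1$ for $r\le1/2$ and to $0$ for $r\ge1$. Given a profile $\Theta$ and $p=(\alpha,\nu,\eps)$ with $\eps$ small, set
\begin{equation}\label{eq:model}
\varphi=\alpha y+\chi(r)\big[(1-y)\,\Theta(\eps r^\nu)+y\,\Theta(-\eps r^\nu)\big].
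\end{equation}
Let $M_p$ be $M$ with the flat metric $dr^2+r^2d\varphi^2$. It has a single corner, of the form \eqref{eq:profile} with profile $\Theta(\eps u)$. With $T=\sqrt t$, write
\[
Z(T,p)=H_{M_p}(T^2).
\]

\begin{lemma}\label{lem:holomorphic}
Let $p_0=(\alpha_0,\nu_0,0)$ with $\alpha_0,\nu_0>0$. There is a complex polydisk about $p_0$ to which $Z(T,\cdot)$ extends holomorphically for all $0<T\le2$, and on which
\[
|(T\partial_T)^kZ|\le C_kT^{-2},\qquad k\ge0.
\]
In the Taylor series $Z=\sum_{m\geq 0} Z_m(T)\eps^m$, the coefficient $Z_m$ is a homogeneous polynomial of weight $m$ in the $\theta_k$, with coefficients depending only on $T,\alpha,\nu$. It is invariant under $\Theta\mapsto\Theta^*$.
\end{lemma}

\begin{proof}
Put $w=\varphi_y$, $b=r\varphi_r$ and $Du=(u_r,u_y/r)$. The area element of $M_p$ is $w\,r\,dr\,dy$, and its energy form is
\[
\int_M\langle G\,Du,Du\rangle\,r\,dr\,dy,\qquad
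G=\begin{pmatrix}w&-b\\-b&(1+b^2)/w\end{pmatrix}.
\]
Near $p_0$, both $w$ and $G$ are holomorphic functions of $p$ with values in $L^\infty(M)$. The form domain does not depend on $p$.

We work in $L^2(M_{p_0})$. Let $A$ be the Laplacian of $M_{p_0}$, let $S_p$ be the operator defined by the form above, and let $W_p$ be multiplication by $w/\alpha_0$. Uniformly in $z\ne0$,
\[
(A+|z|)^{-1/2}(S_p-zW_p)(A+|z|)^{-1/2}=\frac{A-z}{A+|z|}+O(|p-p_0|)
\]
in operator norm. For $|\arg z|\ge\pi/4$ and $p$ in a small polydisk, the right side has a uniformly bounded inverse. Hence $R_p(z)=(S_p-zW_p)^{-1}W_p$ is holomorphic in $p$ with values in the Hilbert--Schmidt operators. H\"older's inequality for Schatten norms and the Weyl bound for $A$ give
\[
\|R_p(z)\|_{HS}^2\le C\Tr(A+|z|)^{-2}\le C'|z|^{-1},\qquad|z|\ge1/4 .
\]
For real $p$ the operator $R_p(z)$ is the resolvent of the Laplacian of $M_p$. Therefore
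\begin{equation}\label{eq:contour}
Z(T,p)=\frac1{2\pi it}\int_\Gamma e^{-tz}\Tr\big(R_p(z)^2\big)\,dz,
\end{equation}
where $\Gamma$ is the clockwise boundary of $\{|\arg z|\le\pi/4\}\cup\{|z|\le1/t\}$. This formula gives the extension and the bounds.

The coefficient of $\eps^k$ in $w$ or $b$ is $\theta_k$ times a function independent of $\Theta$. Expanding $R_p$ in a Neumann series in \eqref{eq:contour} proves the claim about $Z_m$. Finally, $y\mapsto1-y$ is an isometry between the models built from $\Theta$ and from $\Theta^*$.
\end{proof}

\subsection{The scaling equation}

For $0<\delta<1/2$, let $I_l(p,\delta)=\sum_mI_{l,m}(\delta)\eps^m$ be the integral of $\omega_l$ over the part of $M_p$ where $r>\delta$. By \eqref{eq:model} and the homogeneity of $\omega_l$,
\begin{equation}\label{eq:K}
-\partial_\delta I_l=\sum_{m\ge0}K_{l,m}\,\eps^m\,\delta^{m\nu-l-1},
\end{equation}
where $K_{l,m}$ does not depend on $\delta$. Define
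\begin{equation}\label{eq:Elm}
E_l=(l-\nu\eps\partial_\eps+\delta\partial_\delta)I_l=\sum_{m\ge0}E_{l,m}\eps^m,\qquad
E_{l,m}=(l-m\nu)I_{l,m}(\delta)-K_{l,m}\delta^{m\nu-l}.
\end{equation}
By \eqref{eq:K}, these do not depend on $\delta$ either. Take $\delta=1/4$, and parametrize the boundary in $r\ge\delta$ independently of $p$. The boundary densities are then polynomials in derivatives of $r$ and $\varphi$, in the speed, and in the inverse of the speed. So all the $E_l$ extend holomorphically to one polydisk about $p_0$.

\begin{lemma}\label{lem:scaling}
Uniformly on a complex polydisk about $p_0$,
\begin{equation}\label{eq:scaling}
F:=(T\partial_T-\nu\eps\partial_\eps)Z\sim\sum_{l\ge-2}E_l(p)\,T^l,\qquad T\to0 .
\end{equation}
\end{lemma}

\begin{proof}
We suppress $\alpha$ and $\nu$, and first take $p$ real. For $\lambda$ near $1$, dilate the model with parameter $\lambda^{-\nu}\eps$ by the factor $1/\lambda$. The result agrees with $M_p$ near the corner, and its heat trace at time $T^2$ is $Z(\lambda T,\lambda^{-\nu}\eps)$. By \eqref{eq:locality},
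\[
Z(\lambda T,\lambda^{-\nu}\eps)-Z(T,\eps)=\sum_{l<N}\big[\lambda^lI_l(\lambda^{-\nu}\eps,\lambda\delta)-I_l(\eps,\delta)\big]T^l+O(T^N).
\]
By Lemma \ref{lem:holomorphic}, the second $\lambda$-derivative of the remainder is $O(T^{-2})$. Taylor's formula with step $T^{N/2+1}$ shows that its first derivative at $\lambda=1$ is $O(T^{N/2-1})$. Since $N$ is arbitrary, \eqref{eq:scaling} holds uniformly for real $p$.

For complex $p$ we apply the two-constants theorem in each variable. It gives a constant $\gamma\in(0,1)$ with the following property. If a holomorphic function is bounded by $c_1$ on a polydisk in $\mathbb C^3$ with real center, and by $c_0\le c_1$ at its real points, then it is bounded by $c_0^\gamma c_1^{1-\gamma}$ on the polydisk of half the radii. The function $F-\sum_{l<N}E_lT^l$ is $O(T^{-2})$ on a fixed polydisk and $O(T^N)$ at its real points. It is therefore $O(T^{\gamma N-2})$ on the smaller polydisk. Again $N$ is arbitrary, and the lemma follows.
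\end{proof}

\section{The corner contribution}\label{sec:corner}

Write $F=\sum_mF_m(T)\eps^m$. Then $(T\partial_T-m\nu)Z_m=F_m$, so
\[
Z_m(T)=T^{m\nu}\Big(Z_m(1)-\int_T^1F_m(\sigma)\,\sigma^{-m\nu-1}\,d\sigma\Big).
\]
If $m\nu\notin\mathbb Z$, inserting \eqref{eq:scaling} gives
\begin{equation}\label{eq:Zm}
Z_m(T)\sim C_mT^{m\nu}+\sum_{l\ge-2}\frac{E_{l,m}}{l-m\nu}\,T^l,
\end{equation}
where, for any $N>m\nu$,
\begin{equation}\label{eq:Cm}
C_m(\alpha,\nu,\Theta)=Z_m(1)+\sum_{l<N}\frac{E_{l,m}}{m\nu-l}
-\int_0^1\Big(F_m(\sigma)-\sum_{l<N}E_{l,m}\sigma^l\Big)\sigma^{-m\nu-1}\,d\sigma .
\end{equation}
If $m\nu$ is an integer $l$, the two terms of order $T^l$ in \eqref{eq:Zm} are replaced by
\begin{equation}\label{eq:log}
(\text{const}+E_{l,m}\log T)\,T^l .
\end{equation}

\begin{proposition}\label{prop:meromorphic}
The function $C_m$ is a homogeneous polynomial of weight $m$ in the $\theta_k$, invariant under $\Theta\mapsto\Theta^*$. Its coefficients extend meromorphically to a complex neighborhood of $\{\alpha>0,\ \nu>0\}$. They are holomorphic except where $m\nu$ is an integer $l$, and near such a point $C_m-E_{l,m}/(m\nu-l)$ is holomorphic.
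\end{proposition}

\begin{proof}
By Lemma \ref{lem:holomorphic}, $Z_m(T)$ takes values in the finite-dimensional space of invariant polynomials of weight $m$. The same is then true of $F_m$, $E_{l,m}$ and $C_m$. For a fixed $\Theta$, the statements about holomorphy follow from \eqref{eq:Cm}, because \eqref{eq:scaling} is uniform in the complex parameters. Each coefficient of the polynomial is a fixed linear combination of its values at finitely many profiles.
\end{proof}

It remains to sum over $m$.

\begin{proposition}\label{prop:sum}
For small real $\eps$, the asymptotic expansion of $Z(T,p)$ is obtained by multiplying the expansion of $Z_m$ by $\eps^m$ and summing over $m$.
\end{proposition}

\begin{proof}
Fix $N$, and choose $m_0$ with $m_0\nu>N$. Let a superscript $>$ denote the part of a Taylor series in $\eps$ with $m\ge m_0$. Integrating $(T\partial_T-\nu\eps\partial_\eps)Z^>=F^>$ along the curve $\rho\mapsto(T/\rho,\rho^\nu\eps)$ gives
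\[
Z^>(T,\eps)=Z^>(1,T^\nu\eps)-\int_T^1F^>(T/\rho,\rho^\nu\eps)\,\frac{d\rho}\rho .
\]
The first term is $O(T^{m_0\nu})$. By Lemma \ref{lem:scaling} and Cauchy's estimates, for $0<\sigma\le1$ and small $\eta$,
\[
F^>(\sigma,\eta)=\sum_{l<N}E_l^>(\eta)\,\sigma^l+O(\sigma^N|\eta|^{m_0}).
\]
The error contributes $O(T^N)$ to the integral. In the other terms, extending the integral to $0<\rho<1$ costs $O(T^{m_0\nu})$. Thus
\[
Z^>(T,\eps)=\sum_{l<N}T^l\sum_{m\ge m_0}\frac{E_{l,m}\eps^m}{l-m\nu}+O(T^N),
\]
which is what \eqref{eq:Zm} predicts. Adding the finitely many terms with $m<m_0$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:expansion}]
Define $\calC_m(\alpha,\Theta)=C_m(\alpha,\pi/\alpha,\Theta)$. For large $R$, the dilate $R\Omega$ agrees near its $j$th corner with the model built from $\Theta_j$ and $p=(\alpha_j,\nu_j,R^{-\nu_j})$. Apply \eqref{eq:locality} to $R\Omega$ and the disjoint union of these models. Proposition \ref{prop:sum} and the identity $H_\Omega(t)=H_{R\Omega}(R^2t)$ give \eqref{eq:expansion}. There is no logarithm at order $t^0$ because $E_{0,0}=-K_{0,0}=0$. There is none at order $t^{1/2}$ because $\beta_j$ is not an integer, so that $m\nu_j\ne1$.

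We now identify these two coefficients for a model with $\nu=\pi/\alpha>1/2$ and $\nu\ne1$. By \eqref{eq:Elm}, if $m\nu\ne l$ then
\[
\frac{E_{l,m}}{l-m\nu}=\lim_{\delta\to0}I_{l,m}(\delta)\qquad\text{whenever $m\nu>l$ or $K_{l,m}=0$.}
\]
For $l=1$ this applies to every $m$, since $\kappa^2=O(\eps^2)$ and $2\nu>1$. So the coefficient of $T$ is the convergent integral $\int\omega_1$. For $l=0$ it applies to every $m\geq1$. The remaining term $Z_0$ is the heat trace of a plane domain with one straight-sided corner, and that corner contributes $(\pi^2-\alpha^2)/(24\pi\alpha)$ \cite{BS,NRS}. Returning to $\Omega$ by \eqref{eq:locality}, we obtain the formula for $a_{1/2}$ and
\[
a_0=\frac1{12\pi}\int_{\partial\Omega}\kappa\,ds+\sum_j\frac{\pi^2-\alpha_j^2}{24\pi\alpha_j}.
\]
The Gauss--Bonnet formula $\int\kappa\,ds=2\pi-\sum_j(\pi-\alpha_j)$ turns this into \eqref{eq:low}.
\end{proof}

\section{The linear and quadratic coefficients}\label{sec:coefficients}

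By Proposition \ref{prop:meromorphic} with $\nu=\pi/\alpha$, the functions $L_m$ and $Q_{ik}$ are meromorphic near the whole half-line $0<\alpha<\infty$. To show that $\calE$ is countable, it suffices to show that none of them vanishes identically.

\subsection{A formula for $L_m(\alpha)$}

Let $\Lambda(\alpha,a)=C_1(\alpha,a,\Theta)$ for the profile $\Theta(u)=u$. If $m$ is odd, the model with profile $u^m$ and parameters $(\alpha,\nu,\eps)$ equals the model with profile $u$ and parameters $(\alpha,m\nu,\eps^m)$. Hence
\begin{equation}\label{eq:LLambda}
L_m(\alpha)=\Lambda(\alpha,m\pi/\alpha).
\end{equation}

\begin{proposition}\label{prop:linear}
The function $\Lambda$ is real analytic on $(0,\infty)^2$, and
\begin{equation}\label{eq:Lambda}
\Lambda(\alpha,a)=2\int_0^\infty s^{1+a}\Big(\frac1{4\pi}-\BH_\alpha(s)\Big)\,ds .
\end{equation}
\end{proposition}

\begin{proof}
Let $X=M_{(\alpha,a,0)}$. At $\eps=0$, each straight side of $X$ moves with outward velocity $V=-\chi(s)s^{1+a}$. Hadamard's formula \cite[Section 2.5]{Hen} gives the derivative of an eigenvalue branch with normalized eigenfunction $u$:
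\[
\dot\lambda=-\int V(\partial_nu)^2\,ds\quad\text{(Dirichlet)},\qquad
\dot\lambda=\int V\big((\partial_su)^2-\lambda u^2\big)\,ds\quad\text{(Neumann)}.
\]
The vertex contributes nothing. Indeed, the usual integration by parts on $\{r>\delta\}$ leaves a term bounded by $C\delta^{1+a}\int_{r=\delta}(|\nabla u|^2+\lambda u^2)$, and this tends to zero along a sequence because $u\in H^1$. Since $|\dot\lambda|\le C\lambda$ for all small $\eps$, we may differentiate the trace term by term. With the notation \eqref{eq:B}, we get
\[
Z_1(T)=-2t\int_0^1\chi(s)\,s^{1+a}\,\BH_X(t,s)\,ds .
\]

On $r\le3/2$, the heat kernels of $X$ and of the infinite sector differ by $O(t^\infty)$, as do their time derivatives. Local estimates on half-disks of radius comparable to $s$ show that $s^2\BH_\alpha(s)$ is bounded near $0$, and that
\[
s^2\big(\BH_X(t,s)-t^{-2}\BH_\alpha(s/T)\big)=O(t^\infty),\qquad 0<s\le1 .
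\]
Comparing the sector with a half-plane in the same way shows that $\BH_\alpha(s)-1/(4\pi)$ decays rapidly as $s\to\infty$. Therefore
\[
Z_1(T)=-\frac1{2\pi T^2}\int_0^1\chi(s)s^{1+a}\,ds+2T^a\int_0^\infty s^{1+a}\Big(\frac1{4\pi}-\BH_\alpha(s)\Big)ds+O(T^\infty).
\]
Comparison with \eqref{eq:Zm} proves \eqref{eq:Lambda} for $a\notin\mathbb Z$. If $a$ is an integer $l$, this expansion has no logarithm, so $E_{l,1}$ vanishes on $\{a=l\}$ by \eqref{eq:log}. By Proposition \ref{prop:meromorphic}, $\Lambda$ has no pole there. Thus $\Lambda$ is real analytic, and \eqref{eq:Lambda} extends to integer $a$ by continuity.
\end{proof}

This proves \eqref{eq:L}. In the Dirichlet case, domain monotonicity of the heat kernel and the Hopf lemma give $\BH_\alpha<\BH_\pi$ for $\alpha<\pi$ and $\BH_\alpha>\BH_\pi$ for $\pi<\alpha<2\pi$; see \cite[Section 5]{LS}. So $L_m(\alpha)$ has the sign of $\pi-\alpha$.

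\subsection{The case $\alpha=\pi/2$}

The heat kernel of a quadrant is the product of two half-line kernels. Substitution in \eqref{eq:B} gives
\[
4\pi\BH_{\pi/2}(s)=\begin{cases}1-e^{-s^2}&\text{(Dirichlet)},\\ 1+(3-4s^2)e^{-s^2}&\text{(Neumann)}.\end{cases}
\]
Hence
\[
\Lambda\Big(\frac\pi2,a\Big)=\frac{\Gamma(1+a/2)}{4\pi}\times\begin{cases}1&\text{(Dirichlet)},\\ 1+2a&\text{(Neumann)}.\end{cases}
\]
By \eqref{eq:LLambda}, $L_m(\pi/2)>0$ for both boundary conditions. So $L_m$ is not identically zero.

\begin{remark}
The value $a=1$ gives a check. It corresponds to one-sided curvatures $\kappa_+=\kappa_-=2$. The resulting numbers $1/(8\sqrt\pi)$ and $3/(8\sqrt\pi)$ are four times the corner terms that \cite{LS} obtains from the spectrum of the half-disk, where $\kappa_++\kappa_-=1$.
\end{remark}

\subsection{A pole of $Q_{ik}(\alpha)$}

\begin{proposition}\label{prop:quadratic}
For even $i$ and $k$, the function $Q_{ik}$ has a pole at $\alpha=(i+k)\pi$.
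\end{proposition}

\begin{proof}
Let $m=i+k$ and $\nu=\pi/\alpha$. At $\alpha=m\pi$ we have $m\nu=1$. By Proposition \ref{prop:meromorphic} and \eqref{eq:Elm},
\[
\lim_{\alpha\to m\pi}(m\nu-1)\,C_m=E_{1,m}=-K_{1,m}.
\]
By \eqref{eq:K}, $K_{1,m}$ is the coefficient of $\eps^mr^{m\nu-2}\,dr$ in $c_*\kappa^2\,ds$, summed over the two sides. These sides are the curves $\varphi=\text{const}+\psi_\pm(r)$, where $\psi_\pm(r)=\Theta(\pm\eps r^\nu)$. To first order in $\Theta$ we have $ds=dr$, and the curvature is, up to sign,
\[
(r\psi_\pm)''=\sum_{j\ge1}(\pm1)^jd_j\,\theta_j\,\eps^jr^{j\nu-1},\qquad d_j=j\nu(j\nu+1)>0 .
\]
Since $m$ is even, the quadratic part of $K_{1,m}$ is
\[
2c_*\sum_{j=1}^{m-1}d_jd_{m-j}\,\theta_j\theta_{m-j}.
\]
The coefficient of $\theta_i\theta_k$ here is positive.
\end{proof}

\subsection{Recovering the profile}

\begin{proof}[Proof of Theorem \ref{thm:inverse}]
We have proved \eqref{eq:L}, the sign statement, and the countability of $\calE$. Let $\alpha\notin\calE$, and suppose that $\Theta$ and $\widetilde\Theta$ have the same invariants $\calC_m$.

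Let $q$ be the least even index for which $\theta_q$ or $\tilde\theta_q$ is nonzero, with $q=\infty$ if there is none. Monomials containing an even index below $q$ vanish at both profiles, and we discard them. We prove by induction on $m$ that
\begin{equation}\label{eq:induction}
\theta_k=\tilde\theta_k\quad\text{for all odd }k\le m\text{ and all even }k\le m-q,
\end{equation}
after replacing $\widetilde\Theta$ by $\widetilde\Theta^*$ at the step $m=2q$ if necessary. The case $m=0$ is empty.

By reflection invariance, every monomial of $\calC_m$ has an even number of factors with even index. So in a remaining monomial any even index is at most $m-q$, with equality only in $\theta_q\theta_{m-q}$. Any odd index is at most $m$, with equality only in $\theta_m$. By \eqref{eq:induction} for $m-1$, all other monomials take the same value at the two profiles. There are four cases.
\begin{itemize}
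\item If $m$ is odd, then $L_m\theta_m=L_m\tilde\theta_m$, so $\theta_m=\tilde\theta_m$.
\item If $m$ is even and $m<2q$, there is nothing to prove, by the choice of $q$.
\item If $m=2q$, then $Q_{qq}\theta_q^2=Q_{qq}\tilde\theta_q^2$. After a reflection, $\theta_q=\tilde\theta_q\ne0$. The reflection does not affect the equalities already established.
\item If $m$ is even and $m>2q$, then $Q_{q,m-q}\,\theta_q(\theta_{m-q}-\tilde\theta_{m-q})=0$, so $\theta_{m-q}=\tilde\theta_{m-q}$.
\end{itemize}
This proves \eqref{eq:induction} for all $m$. The two profiles therefore have the same Taylor series, and they coincide.
\end{proof}

\section{From a corner to the whole domain}\label{sec:global}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By the formula for $a_{1/2}$, the domain $\widetilde\Omega$ is not a polygon. By Lemma \ref{lem:profile}, all profiles of both domains are nonzero.

Call two positive numbers \emph{commensurable} if their ratio is rational, and define the \emph{class} of a corner to be the commensurability class of its exponent $\nu$. Say that an irrational class \emph{occurs} if the common heat expansion has a nonzero term $t^{\mu/2}$ with $\mu$ in that class. By \eqref{eq:expansion}, a class that occurs contains a corner of each domain. Put $e(\beta)=\beta+\beta^{-1}-2$, which is positive for $\beta\ne1$.

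\smallskip
\emph{Step 1: the angles in cases (a) and (b).} The corners of $\Omega$ lie in distinct irrational classes. Each has some $\calC_m\ne0$, by Theorem \ref{thm:inverse} applied with $\widetilde\Theta=0$. So the class of every corner of $\Omega$ occurs.

We claim that every irrational class containing a corner of $\widetilde\Omega$ also occurs. In case (a) the same argument applies. In case (b), the convex domain $\widetilde\Omega$ lies in its tangent sector at each corner. Hence $\widetilde\Theta(u)\ge0\ge\widetilde\Theta(-u)$ for small $u>0$. The first nonzero coefficient $\tilde\theta_m$ therefore has odd index and is positive. If the corner is irrational, its first nonzero invariant is $\calC_m=L_m\tilde\theta_m$, and this is positive because the angle is less than $\pi$. The terms of lowest order in a given irrational class thus cannot cancel, which proves the claim.

It follows that every irrational corner of $\widetilde\Omega$ is commensurable with exactly one corner of $\Omega$. Write the angles of $\widetilde\Omega$ that are commensurable with $\alpha_j$ as $r_{j1}\alpha_j,\dots,r_{jk_j}\alpha_j$, with $r_{ji}\in\mathbb Q$ and $k_j\geq1$. Equality of the constant terms gives
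\[
\sum_je(\beta_j)=\sum_j\sum_{i=1}^{k_j}e(r_{ji}\beta_j)+\sum_{\tilde\beta\in\mathbb Q}e(\tilde\beta),
\]
where the last sum runs over the rational corners of $\widetilde\Omega$. By linear independence,
\[
\sum_ir_{ji}=\sum_ir_{ji}^{-1}=1\qquad\text{for each }j.
\]
The Cauchy--Schwarz inequality gives $k_j=1$, and then $r_{j1}=1$. The last sum is therefore zero, so it is empty. Thus the two domains have the same angles.

\smallskip
\emph{Step 2: the angles in case (c).} The coefficient of $t^{\nu_j/2}$ is $L_1\theta_1\ne0$. Hence $\widetilde\Omega$ has a corner with $\tilde\beta=m_j\beta_j$ for some integer $m_j\geq1$, and these corners are distinct for distinct $j$. For $m\ge2$ and $\beta>1/\sqrt2$,
\[
e(m\beta)-e(\beta)=(m-1)\Big(\beta-\frac1{m\beta}\Big)>0 .
\]
Equality of the constant terms forces every $m_j$ to be $1$ and excludes any further corner. Again the two domains have the same angles.

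\smallskip
\emph{Step 3: one corner.} The angles are irrational multiples of $\pi$ and are pairwise incommensurable. So in each domain the coefficient of $t^{m\nu_1/2}$ comes only from the corner of angle $\alpha_1$. By Theorem \ref{thm:inverse}, the two profiles there agree up to reflection. After applying an isometry, we may assume that $\Omega$ and $\widetilde\Omega$ coincide near $P_1$.

\smallskip
\emph{Step 4: continuation.} Follow both boundaries counterclockwise from $P_1$, parametrized by arc length. They are real analytic between corners, so they coincide until one of them reaches a corner $P$. In polar coordinates at $P$, the common arc satisfies
\begin{equation}\label{eq:incoming}
\varphi=\text{const}+c\,r^{m\nu}+o(r^{m\nu}),\qquad c\ne0,
\end{equation}
where $\nu$ is the exponent of that corner and $m$ is the order of its profile. Since $m\nu$ is not an integer, this arc is not part of a regular analytic curve through $P$. Hence $P$ is a corner of both domains.

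The exponent in \eqref{eq:incoming} shows that the two angles at $P$ are commensurable. They belong to the same list of pairwise incommensurable angles, so they are equal. The two profiles at $P$ agree for small $u<0$, because they describe the same arc. Being analytic, they also agree for small $u>0$. Thus the domains coincide near $P$, and we may continue along the next side.

After finitely many steps we return to $P_1$. Hence $\partial\Omega=\partial\widetilde\Omega$, and the two domains are equal.
\end{proof}

\end{document}
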